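\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}[1]{[\![#1]\!]}
\newcommand{\les}{\preccurlyeq}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} {\it #2}.}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Sharpness of the double exponential bound]{Sharpness of the double exponential bound for the Euler equation without boundary}
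\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q31, 76B03, 76B47}
\keywords{Euler equation, growth of the vorticity gradient, small scale creation, Bahouri--Chemin solution, Orr mechanism}

\begin{abstract}
For the two-dimensional Euler equation with bounded and integrable vorticity, an initial vorticity gradient of size $M$ is at most $M^{Ce^{Ct}}$ at time $t$. We prove that this classical estimate is sharp on the torus and on the plane, without boundary and without forcing. For every $k$ there is $c>0$ such that, for every $T$ and every large $M$, some smooth compactly supported vorticity, bounded by one and of $C^k$ norm at most $M$, has gradient at least $cM^{ce^{ct}}$ for $0\le t\le T$. In particular the solution has finite energy. The proof builds a chain of Bahouri--Chemin crosses. Each cross uses its strain to assemble, in a fixed time, a smaller cross whose strain is larger by a fixed factor.
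\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The two-dimensional Euler equation}

We study the equation
\be\label{euler}
\pa_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad \omega_{|t=0}=\omega_0,
\ee
on $\R^2$, where $K(x)=x^\perp/(2\pi|x|^2)$, and on $\T^2=(\R/2\pi\mathbb Z)^2$ with the periodic kernel. Smooth solutions are global \cite{Wolibner,Holder,Yudovich}. Assume that $\|\omega_0\|_{L^1}+\|\omega_0\|_{L^\infty}\le1$ and $\|\nabla\omega_0\|_{L^\infty}\le M$, with $M\ge2$. The strain $\|\nabla u\|_{L^\infty}$ is at most a multiple of $\log(2+\|\nabla\omega\|_{L^\infty})$, and this logarithm increases at most at the rate of the strain. Hence
\be\label{upper}
\|\nabla\omega(t)\|_{L^\infty}\le M^{Ce^{Ct}}.
\ee
The factor $e^{Ct}$ describes a feedback: small scales produce strain, and strain produces smaller scales. We ask whether this feedback can take place away from a boundary.

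\subsection{Small scale creation}

The logarithm in the strain is attained by the cross of Bahouri and Chemin \cite{BC}. A cross smoothed at scale $M^{-1}$ has a strain of order $\log M$, which accounts for a growth $M^{ct}$. To go further, the solution must increase its own strain.

\medskip\noindent{\it Domains with boundary}. Kiselev and \v Sver\'ak \cite{KS} proved that \eqref{upper} is sharp in the disk, with one solution and for all times; see also Xu \cite{Xu} and Zlato\v s \cite{Zhalf}. The boundary acts there as an infinitely thin interface between opposite vorticities. The corresponding question in the bulk is raised at the end of \cite{KS}.

\medskip\noindent{\it The torus}. Denisov \cite{D09} obtained superlinear growth for smooth data, and Zlato\v s \cite{Z15} obtained exponential growth for $C^{1,\alpha}$ data. In \cite[Section 1]{D15}, Denisov asks how the norm at a fixed time depends on the initial norm when the latter tends to infinity. He proves that the gradient can be multiplied by $\lambda^{e^T-1}$ before time $T$, for any $\lambda$. The initial gradient is much larger than this factor, and he points out that the result is far from showing that \eqref{upper} is sharp.

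\medskip\noindent{\it The whole plane}. Linear and superlinear growth for compactly supported data are proved in \cite{CJ,JYZ,DMW}, and generic growth is studied in \cite{AS}. Chen and Zhang \cite{CZ} obtained double exponential growth for all large times by placing infinitely many dilated crosses far apart. Del Pino, Musso and Wei \cite{DMW} then obtained arbitrarily fast growth in the same class. These solutions have infinite energy and unbounded initial strain, so that \eqref{upper} does not apply to them. For finite energy, the rates in \cite{CZ,DMW} are $\exp(o(t))$.

\subsection{Statement of the result}

\begin{theorem}[Sharpness without boundary]\label{main}
Consider \eqref{euler} on $\T^2$ or on $\R^2$. For every integer $k\ge1$ there exists $c=c(k)>0$ with the following property. For every $T>0$ and every $M\ge M_0(k,T)$, there exists $\omega_0\in C^\infty_c(B_1)$, odd in $x_2$, with
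$$\|\omega_0\|_{L^1}+\|\omega_0\|_{L^\infty}\le1,\qquad\|\omega_0\|_{C^k}\le M,$$
whose solution satisfies
\be\label{lower}
\|\nabla\omega(t)\|_{L^\infty}\ge cM^{ce^{ct}},\qquad0\le t\le T.
\ee
More generally, $\|\omega(t)\|_{C^{0,\beta}}\ge cM^{c\beta e^{ct}}$ for $0<\beta\le1$ and $0\le t\le T$.
\end{theorem}

\subsection{Comments on the result}

\noindent1. {\it The optimal power}. Let $X$ be $C^k$ with $k\ge1$, a H\"older space, or $H^s$ with $s>1$. Let $p_X(t)$ be the infimum of the powers $p$ for which $\|\omega(t)\|_X\lesssim_t(2+\|\omega_0\|_X)^p$ holds under the above normalization. Theorem \ref{main}, the Sobolev embedding and the classical upper bounds give
$$c_Xe^{c_Xt}\le p_X(t)\le C_Xe^{C_Xt},\qquad t\ge0.$$
This answers Denisov's question, up to the values of the constants.

\medskip\noindent2. {\it What is not proved}. The constant $c$ is independent of $T$, but the datum is not. We do not construct a single solution which grows double exponentially as $t\to+\infty$, and that form of the question of \cite{KS} remains open.

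\medskip\noindent3. {\it Earlier ideas used here}. The reduced equation of Section \ref{scross} is a form of the key lemma of \cite{KS}, in the spirit of the models of \cite{CKY,EJ}. Small perturbations are amplified by the mechanism of Orr \cite{Orr}. Lemma \ref{stretch} is a version of Chemin's striated regularity \cite{Chemin} which is uniform in the strain. Cascades in which each layer amplifies the next one were developed by C\'ordoba and Mart\'inez-Zoroa \cite{CM} in dimension three.

\subsection{Strategy of the proof}

All our vorticities are odd in $x_2$, and we call $\{x_2=0\}$ the {\it wall}. A smooth vorticity vanishes there, and its amplitude cannot grow. A cross with more scales must therefore be assembled from vorticity which is already present.

\step1{Crosses with a prescribed strain} A vorticity which is odd in both variables and occupies about $N$ dyadic scales can produce at its center a strain $N\fa(t)$, where $\fa$ is prescribed and may change sign. It is stable under perturbations which break the symmetry in $x_1$, with a loss $e^{O(\sqrt N)}$ only.

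\step2{Turning a layer} The cross stretches a thin horizontal layer along the wall, and then reverses its strain. The layer comes back as a thin vertical filament. When the filament is longest, a very small vorticity, the {\it seed}, displaces it horizontally by a prescribed function of the height. The strain is then reversed again, and the displacement is amplified. We call this sequence a {\it cycle}.

\step3{Assembling the next cross} A first cycle creates a layer whose cross-section is a long table of prescribed functions of one variable. In a second cycle, the seed brings one entry of the table to the vertical axis at each height. The entries are the horizontal sections of the next cross, which has $RN$ scales. Neither $R>1$ nor the time needed depends on the generation.

\medskip
Section \ref{sprelim} contains the general tools. Sections \ref{scross}, \ref{scycle} and \ref{sproof} carry out the three steps.

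\medskip\noindent{\bf Notations}. The parameter $N$ tends to infinity while $k$ and $T$ are fixed, and
$$\e x:=e^{-xN}.$$
The letter $C$ denotes absolute constants. The constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $k$, on $T$ and on the order of differentiation. We write $f\les g$ if $f\le e^{o(N)}g$, and $f\approx g$ if $f\les g\les f$. A quantity is {\it negligible} if it is $O(\e x)$ for every $x$.

We describe vorticities in the upper half-plane. A {\it part} of the vorticity is a summand of it which is transported by the full velocity. The {\it level} of a point is $-N^{-1}\log|x_1x_2|$. The {\it vertical region} is $\{|x_1|\le x_2\}$, and its complement is the {\it horizontal region}. A field is {\it harmonic} where it has no curl and no divergence.

\section{Preliminaries}\label{sprelim}

\subsection{Elementary tools}

For bounded $f$,
\be\label{area}
\int\frac{|f(y)|}{|x-y|}dy\lesssim\min\Big(\|f\|_{L^1}^{1/2},\frac{\|f\|_{L^1}}{\dist(x,\supp f)}\Big).
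\ee
All our data have $C^j$ norms $e^{O(N)}$ for every $j$, and so have the solutions on $[0,T]$. By interpolation, a negligible $L^2$ error between such functions is negligible in every $C^j$.

The datum will contain parameters which must be adjusted to the solution itself. The next lemma allows us to adjust them one at a time.

\begin{lemma}[Selection of parameters]\label{select}
Let $\mathcal G_0=\prod_{i\le n}\mathcal K_i$ be a product of nonempty compact convex subsets of Banach spaces. For each $i$, let $\varphi_i:\mathcal G_{i-1}\to\mathcal K_i$ be continuous, and let $\mathcal G_i=\{p\in\mathcal G_{i-1}:p_i=\varphi_i(p)\}$. Then $\mathcal G_n\ne\emptyset$.
\end{lemma}

\begin{proof}
The sets $\mathcal G_i$ are closed. By Dugundji's theorem \cite{Dug}, $\varphi_i$ extends continuously to a map $\mathcal G_0\to\mathcal K_i$. A Schauder fixed point of the product map belongs to each $\mathcal G_i$, by induction.
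\end{proof}

We say that we {\it select} $p_i=\varphi_i$. The only thing to check is that $\varphi_i\in\mathcal K_i$ when the earlier equations hold, whatever $p_i$ and the later parameters are. All our $\varphi_i$ are read from the flow and are continuous. A scalar equation $h=0$, with $h<0$ at the left end of an interval and $h>0$ at the right end, has this form: project $p_i-h$ on the interval.

\subsection{Thin layers}

A thin and smooth layer is almost passive, even in a large strain. Fix $Q\ge1$, and let
$$\Theta=\e{-Q},\qquad\kappa=\e{100Q}.$$
Let $f$ be a part of the vorticity, and write $u=V+K*f$ on a time interval $I$. A {\it chart} is a map $\Phi_t(z)$, defined for $|z_1|<1$ and $z_2$ in an interval, and transported by $V$. Its {\it leaves} are the curves $z_2=\rm const$. We consider disjoint charts, mirror images included, with the following properties for some $\ell(t)$, $\ell'(t)$ and $\tau\le\kappa^{10}$.
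\begin{enumerate}
\item[(a)] $|\pa_1\Phi|\sim\ell$, and $|\nabla^j\Phi|\lesssim\ell$ for $j\ge1$. The Jacobian divided by $\ell\ell'$ is bounded, together with its inverse and its derivatives.
\item[(b)] Initially $|\pa_1^i\pa_2^j(f\circ\Phi)|\lesssim\tau^{-j}$. On the support, $z_2$ lies in intervals of length $\tau$, whose total length over all charts is $\les\Theta\tau$.
\item[(c)] Within distance $5\kappa\ell$ of these leaves, $|\nabla V|\le CN$ and
$$\int\frac{|f(y)|}{|x-y|+\kappa\ell}dy\le\kappa^{10}\ell'.$$
\item[(d)] The particles of $f$ in the charts stay within $\kappa\ell$ of their $V$-trajectories. If one of them has $|z_1|\le\frac34$, then any particle of $f$ within $5\kappa\ell$ of it belongs to a chart, and has the same $z_1$ up to $N^{-3}$.
\end{enumerate}
A chart can be discarded once it is out of reach of the others for good. Let $g$ be the kernel $\frac1{2\pi}\log(|x|/\kappa\ell)$, smoothly cut off at $|x|=\kappa\ell$, and let $K^\sharp=K-\nabla^\perp g$.

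\begin{lemma}[Thin layers]\label{thin}
Let $Z_t$ be the charts transported by $V+K^\sharp*f$. Then $|\nabla^j(\Phi_t^{-1}Z_t-{\rm id})|\lesssim\kappa^{10-j}$. On the support of $f$ and for $|z_1|\le\frac12$, the flow of $u$, read in the coordinates $(\theta,\zeta)=(z_1/\kappa,z_2/\tau)$ of $Z_t$, is ${\rm id}+O(\kappa^{1/4})$ in every $C^j$.

If the velocity or the initial positions are perturbed by at most $\epsilon$, the conclusion holds up to an error $\epsilon^{1/C}e^{CN|I|}$ in the positions, and a negligible one.
\end{lemma}

\begin{proof}
By (a) and (c), the field $K^\sharp*f$ read in the chart $\Phi$ has derivatives $O(\kappa^{10-j})$. This gives the first assertion. Put $\rho=\kappa\ell$ and $\eta=\kappa^9$. Then $|Z_\theta|\sim\rho$, the higher $\theta$-derivatives of $Z$ are $O(\kappa\rho)$, and all derivatives which involve $\zeta$ are $O(\eta\rho)$. The Jacobian $\mathcal J$ of $Z$ in $(\theta,\zeta)$ is a constant times a harmless smooth factor, which we omit. The equation reads
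$$\pa_tf+\{\Psi[f],f\}=0,\qquad\Psi[f]=\mathcal J^{-1}(g*f)\circ Z.$$

\step1{Estimates on $\Psi$} We write $\|\cdot\|$ for $C^j$ norms in $(\theta,\zeta)$, and we allow each inequality to lose finitely many derivatives. For $F$ supported as in (b),
\be\label{Psi}
\|\Psi[F]\|\les\Theta\|F\|,\qquad\|\pa_\zeta\Psi[F]\|+\|\Psi[\pa_\zeta F]\|\les\Theta\eta\|F\|.
\ee
Indeed, $\Psi[F]$ is the integral in $\zeta$ of single layer potentials of smooth densities on the leaves. Such a potential and its gradient are smooth at scale $\rho$ on each side of the leaf, up to the leaf, and any other leaf lies on one side. For $\Psi[\pa_\zeta F]$ we integrate by parts, which produces the density $FZ_\zeta$. This bounds the $\theta$-derivatives of $\Psi$ and $\Psi_\zeta$. The remaining derivatives follow from
$$\pa_\zeta\big(|Z_\theta|^2\Psi_\zeta-Z_\theta\cdot Z_\zeta\Psi_\theta\big)+\pa_\theta\big(|Z_\zeta|^2\Psi_\theta-Z_\theta\cdot Z_\zeta\Psi_\zeta\big)=\mathcal J\Delta(g*F),$$
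where $\mathcal J\lesssim\eta\rho^2$.

The initial value $f^0$ satisfies $\|\pa_\theta f^0\|\lesssim\kappa$. Two leaves at distance $O(\rho)$ make an angle $O(\kappa^{1/2})$, since they do not cross and have curvature $O(\kappa/\rho)$. Shifting $\theta$ by at most one therefore changes the local configuration by a translation and an error $O(\kappa^{1/2})$. By interpolation, $\|\pa_\theta\Psi[f^0]\|\lesssim\Theta\kappa^{1/3}$.

\step2{An approximate solution} Define $f^{n+1}=f^0-\int\{\Psi[f^n],f^n\}dt$, on slightly decreasing ranges of $z_1$. The supports do not grow. Since $\{\Psi,f\}=\pa_\zeta(f\Psi_\theta)-\pa_\theta(f\Psi_\zeta)$, we can write $f^{n+1}-f^n=\pa_\zeta F_n+r_n$. By \eqref{Psi},
$$\|F_{n+1}\|\les\Theta^2\kappa^{1/3}\|F_n\|+\Theta\|r_n\|,\qquad\|r_{n+1}\|\les\Theta\eta(\|F_n\|+\|r_n\|).$$
Thus $\|F_n\|+\eta^{-1/2}\|r_n\|\lesssim\kappa^{(n+1)/4}$. The flow $\widetilde X$ of $V+K^\sharp*f+\nabla^\perp g*f^n$ has the properties stated in the lemma, and it transports $f^0$ to $f^n$ up to $O(\kappa^{n/4})$. The field $\nabla^\perp g*f^n$ has a bounded gradient. Indeed, its derivative along the leaves is bounded by the layer potential estimate, and the other one by its curl and its divergence.

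\step3{Comparison} Let $X$ be the true flow. Let $\delta_i(t)$ be the $L^2$ norm of $X-\widetilde X$ on the particles of $f$ with $|z_1|\le0.7-iN^{-3}$. Loeper's inequality \cite[Proposition 3.1]{Loeper} bounds the $\dot H^{-1}$ distance of two bounded densities of equal mass by their quadratic Wasserstein distance. We apply it to the positive and negative parts of $f$. By (c), (d) and the finite range of $g$,
$$\delta_{i+1}'\le CN\delta_{i+1}+O(\delta_i)+\epsilon+\kappa^{n/4}e^{O(N)}.$$
We iterate this $N^2$ times. The contribution of $\delta_0$ carries the factor $1/(N^2)!$, and $n$ is arbitrary. Hence the error is $\epsilon e^{CN|I|}$ plus a negligible term. Since the velocities are log-Lipschitz, interpolation gives the uniform bound.
\end{proof}

\subsection{Horizontal stretching}

We now consider a vorticity in a strain $a(t)(x_1,-x_2)$ with $a\sim N$. After division of the lengths by $\exp\int a$, the velocity is
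$$(0,-2ax_2)+v,\qquad v=K*\omega+v_0.$$
We work in a slab $|x_1|<W$ and assume there that
$$\int\frac{|\omega(y)|}{|x-y|}dy\les w_\sharp,\qquad1\le w_\sharp\le\e1W.$$
The field $v_0$ is harmonic. In our applications it is smaller than all the other quantities involved, and we omit it.

We use the following theorem of Dong \cite{Dong}. Let $\dv(\mathsf A\nabla\phi)=\dv\mathsf g$ in $B_1$, with $\mathsf A$ uniformly elliptic. Assume that $\mathsf A$ and $\mathsf g$ are bounded, and $C^{1/2}$ in $x_1$ uniformly in $x_2$. Then $\nabla\phi$ has the same regularity in $B_{1/2}$, with a bound in terms of these norms and of $\|\phi\|_{L^2}$.

\begin{lemma}[Horizontal regularity]\label{stretch}
Assume that initially, in the slab, $|\pa_1\omega|\lesssim1$, $|\nabla^j\omega|\lesssim\Theta^j$, and the horizontal sections of $\supp\omega$ have bounded measure. Then $|\nabla v|\lesssim1$ for $|x_1|\le W/2$. The images of the horizontal lines have slope $O(1/N)$. Along these curves, $\omega$, the slope and the logarithm of the spacing have derivatives $O(\Theta^j)$. Moreover $|\nabla^j\omega|\lesssim(\Theta e^{2\int a})^j$.
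\end{lemma}

\begin{proof}
Let $\mu$ be the slope of these curves, and $e^h$ their horizontal stretching factor, so that their spacing is $e^{-h}$ times a function of time. Along the trajectories,
$$\dot\mu=-2a\mu+\pa_1v_2+\mu(\pa_2v_2-\pa_1v_1)-\mu^2\pa_2v_1,\qquad\dot h=\pa_1v_1+\mu\pa_2v_1.$$
We work in a slab whose half-width decreases linearly from $W$ to $0.9W$. Particles can only leave it. Let $d$ be the distance to its boundary. Let $n(t)-2$ be the largest $C^{1/2}$ seminorm of $\omega$, $\mu$ and $h$ along the curves in this slab.

On a disk of radius $r=c\min(d,n^{-2})$, take as coordinates $x_1$ and the height of the curve above the center. Then $\Delta v=\nabla^\perp\omega$ has the form considered by Dong, with universal constants at scale $r$. The area of the support in a disk of radius $\varrho\in[1,d]$ is at most $O(\varrho)\exp(C\sup|h|)$. Bounding the quadratic mean of $\nabla v$ by the singular integral, we obtain
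$$|\nabla v|+r^{1/2}[\nabla v]_{1/2}\lesssim\log\frac1r+\sup|h|+\min\Big(N,\frac{e^{o(N)}w_\sharp}d\Big),$$
where the seminorm is taken along the curves. Since $d$ decreases at a speed $\gtrsim W$, the terms involving $d$ have time integral $o(1/N)$ along each trajectory. Hence $\log n+\sup|h|$ satisfies a linear Gronwall inequality. This proves the first two assertions.

The coefficients are now under control in a smaller slab. We differentiate the elliptic equation along the curves at scale $\Theta^{-1}$, and we use the usual interior weights. At each order the resulting inequality is linear in the highest norm, and induction gives the third assertion. The last one follows in the same way from the Schauder estimates at the decreasing scale $\Theta^{-1}e^{-2\int a}$.
\end{proof}

The next lemma says that the curve which ends up vertical is much less oscillatory than the vorticity. The gain $N^{-1}$ will allow us to prescribe the values of the vorticity on this curve.

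\begin{lemma}[The stable curve]\label{stable}
In the setting of Lemma \ref{stretch}, assume that at some time $t'$, and for $x_2$ in an interval $I$, the vorticity in the slab is $G(x_1-\gamma(x_2))+O(e/N)$, with sections of bounded measure. Here $G$ is Lipschitz with bounded support, $|\gamma|\le W/4$, and $[\gamma]_{C^{1/2}}\le E_0\le1$. Assume also that
$$w_\sharp\min(W,|I|)^{-1/2}\le\e1E_0.$$
Then a curve in $|x_1|\le W/4$ which is vertical at a later time is, at time $t'$, a graph $x_1=x_*(x_2)$. On the middle third of $I$,
$$|x_*(y)-x_*(y')|\lesssim N^{-1}E_0|y-y'|^{1/2}+e.$$
\end{lemma}

\begin{proof}
Let $\Lambda=\exp(-2\int_{t'}^ta)$ and $E=E_0\Lambda^{-1/2}$. Label the particles at time $t'$ by $s=x_1-\gamma(x_2)$ and $y=x_2$. For two labels put $d=\Lambda|y-y'|$, so that $q=Ed^{1/2}$ does not depend on time. Since $|\nabla v|\lesssim1\ll a$, the vertical cone is invariant backward in time. Hence the curve is a graph, and its points with labels $y$, $y'$ are at distance $\sim d$.

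We let $I$ shrink linearly in time to its middle third. The vorticity outside the slab, or with labels outside the current interval, creates a field whose $C^{1/2}$ seminorm is $\les w_\sharp\dist^{-1/2}$. Its total effect on a pair of particles is $o(q/N)$. The same holds for the missing ends of the infinite strips used below. We disregard these terms.

While $E\le1$, let $\mathsf M(t)\ge1$ be the best constant in
$$|X(s,y)-X(s,y')-(0,\Lambda(y-y'))|\le\mathsf M(q+e).$$
Conservation of the area between two curves $y=\rm const$ at unit distance gives $X_1(s',y)-X_1(s,y)=s'-s+O(\mathsf M(E+e))$. Seen from the label $y$, the vorticity is therefore a vertical strip $G(x_1-c)$ in which a particle at distance $z$ has been moved by $O(\mathsf M(E\sqrt{1+z}+e))$. The velocity of the exact strip is vertical, and it is a Lipschitz function of $x_1-c$. Since $|\nabla K|\lesssim z^{-2}$ and $G$ is Lipschitz, the rest of the velocity is $O(\mathsf M(E+e))$ in $C^{3/4}$ on unit disks. It follows that $\mathsf M'\lesssim\mathsf M$, and hence $\mathsf M\lesssim1$.

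The horizontal velocities of our two points thus differ by $O(E\min(1,d)^{3/4}+e)$ while $E\le1$. Afterwards they differ by $O(\min(d,\log(2+d)))$, because the support has area $O(\varrho)$ in disks of radius $\varrho\ge1$. Now $d=q^2/E^2$ and $dt=dE/(aE)$. The time integrals are therefore $O(q/N+e)$.
\end{proof}

\section{Crosses with a prescribed strain}\label{scross}

\subsection{The reduced equation}

In the first quadrant we use the coordinates $x_i=\e{s_i}$ and the derivatives $D_i=x_i\pa_i$. Given an outer strain $a(t)$, consider
\be\label{reduced}
\pa_tF+A(t,\min s)(\pa_{s_2}-\pa_{s_1})F=0,\qquad A(t,\sigma)=a(t)+\int_{-\infty}^\sigma F(t,\sigma',\sigma')d\sigma'.
\ee
The level $s_1+s_2$ is conserved, and the field is Lipschitz when $F$ is bounded. Compactly supported Lipschitz data thus have global Lipschitz solutions, by characteristics.

\begin{lemma}[Odd crosses]\label{odd}
Let $F$ be such a solution, and let $b(t)=Na(t)+o(N)$. Let $\Omega$ be odd in both variables and transported by
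$$v=K*\Omega+b(t)(x_1,-x_2)=:(x_1g_1,x_2g_2).$$
Assume that initially $\Omega$ is $\frac\pi2F$, mollified at scale $1/N$ in $s$. Then on bounded time intervals
$$|D\Omega|\lesssim N^{-1},\qquad|g_1+g_2|+|Dg|\lesssim1,\qquad g_1=NA(t,\min s)+o(N),$$
and $|\nabla v|\le|g_1|+O(1)$. On the wall, $D_1g_1=-F(t,s_1,s_1)+o(1)$ and $D_1^2g_1=o(1)$.
\end{lemma}

\begin{proof}
For odd functions of one variable, let $P_\tau f=\frac{\sqrt\tau}xe^{\tau\pa^2}f$. Then
$$\Psi:=-\frac{\Delta^{-1}\Omega}{x_1x_2}=\int_0^\infty(P_\tau\otimes P_\tau)\Omega\,\frac{d\tau}\tau,$$
with $g_1=b+\Psi+D_2\Psi$ and $g_2=-b-\Psi-D_1\Psi$. Let $\|\cdot\|_j$ be the $C^j$ norm defined with $D$. The heat kernel gives $|P_\tau f|\lesssim\min(1,\sqrt\tau/x)\|f\|_0$, and
$$|D^jP_\tau f|\lesssim\min(x^2/\tau,\sqrt\tau/x)\|f\|_j,\qquad|D^jP_\tau f|\lesssim\|f\|_{j-1}\qquad(j\ge1).$$
Hence $|D^j\Psi|\lesssim\|\Omega\|_j$ for $j\ge1$, and $|\pa_1v_2|+|\pa_2v_1|\lesssim\|\Omega\|_2$. Also $|D^5\Psi|\lesssim N\|\Omega\|_4$, because $\|\Omega\|_5\le e^{O(N)}$.

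Let $Y_j$ be the largest derivative of $\Omega$ of order between $1$ and $j$. The transport equation gives
$$Y_3'\lesssim(1+Y_3)Y_3+Y_4Y_1,\qquad Y_4'\lesssim(1+Y_3)Y_4+N(1+Y_4)Y_2,$$
and $Y_2'\lesssim(1+Y_3)Y_2$. By continuity, $Y_3\lesssim1/N$ and $Y_4\lesssim1$. We may therefore freeze $\Omega$ at the point $(\sqrt\tau,\sqrt\tau)$ in the integral. Since $P_\tau1\to\pi^{-1/2}$ as $x/\sqrt\tau\to0$,
$$\Psi=\frac2\pi\int_{|x|}^\infty\Omega(r,r)\frac{dr}r+O(1).$$
The same freezing applies to the derivatives of $\Psi$ on the wall. So $\frac2\pi\Omega$ solves \eqref{reduced} up to $o(1)$, and Gronwall's lemma concludes.
\end{proof}

\subsection{Stability without the second symmetry}

For a function $\delta$ and a field $w$, let
$$J[\delta]=\int|x_1x_2|\,\delta^2dx,\qquad\cW[w]^2=\int_0^\infty\sup_{|x|=r}|rw|^2\,\frac{dr}r.$$
The functional $J$ is invariant under the linear strain. This is why the growth rate below is much smaller than $N$.

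\begin{lemma}[Stability]\label{stab}
Let $\omega^e$ be bounded, odd in $x_2$, supported in $|x|\le e^{O(N)}$, and transported by $K*\omega^e+b(t)(x_1,-x_2)+\mathsf r$. Let $\delta=\omega^e-\Omega$. Then, up to negligible terms,
$$\|\delta\|_{L^1}+\cW[K*\delta]\les J[\delta]^{1/2}\les J[\delta]^{1/2}_{\rm initial}+\sup_t\cW[\mathsf r].$$
Only the values of $\mathsf r$ on the supports of $\omega^e$ and $\Omega$ matter.
\end{lemma}

\begin{proof}
Use the variables $\log r$ and $\vartheta$, and let $\mathsf m=|\sin\vartheta\cos\vartheta|$. Then $J=\iint(r^2\delta)^2\mathsf m$. The angles with $\mathsf m\le\e x$, for $x$ large, are negligible. The Cauchy--Schwarz inequality then gives
\be\label{CS}
\int\|r^2\delta(\cdot,\vartheta)\|_{L^2(dr/r)}d\vartheta\lesssim\sqrt N\,J^{1/2}.
\ee
This bounds $\|\delta\|_{L^1}$.

Let $w=K*\delta$. The contribution to $rw$ of one ray and of its mirror image is a convolution of $r^2\delta$ in $\log r$. Its kernel decays exponentially, and near zero it is a sum of Cauchy kernels and of a bounded function. By the maximal estimate for Cauchy integrals, the supremum over the angle of $x$ is bounded on $L^2$. Hence $\cW[w]\lesssim\sqrt NJ^{1/2}$.

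The function $\delta$ is transported by $v+w+\mathsf r$, with the source $-(w+\mathsf r)\cdot\nabla\Omega$. By Lemma \ref{odd},
$$J'\lesssim J+\int|x||w+\mathsf r|\,(\delta^2+N^{-1}|\delta|)\,dx.$$
Since $\delta$ is bounded, $\int\delta^2d\vartheta\lesssim(\int\delta^2\mathsf m\,d\vartheta)^{1/2}$. With \eqref{CS} we obtain $J'\lesssim\sqrt NJ+\cW[\mathsf r]J^{1/2}$.
\end{proof}

\subsection{The program of a cross}

The new cross will be assembled in the vertical region, with errors along the vertical axis. It is pushed into place by its predecessor before a time $t_0$. It expels the errors from its center before a time $t_1$, and it then runs its program. We fix $B=400$.

\begin{proposition}[Program]\label{program}
Let $R\ge1$. Let $0\le a\le1/R$, with $a=1/R$ for $t\le t_0-1$ and $a=0$ for $t\ge t_0$. There exists $t_1=t_0+K_0(R)$ such that, for every Lipschitz $\fa:[t_1,\infty)\to[-1,1]$ which is eventually zero, \eqref{reduced} has a solution with the following properties.
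\begin{enumerate}
\item $1\le\|F\|_{L^\infty}\le C$. On the support the level is at most $10$, and $\min s\ge-\frac12$ for $t\ge t_0$.
\item Let $t\ge t_1$. Then $A=\fa(t)$ for $\sigma\ge5$, and $A\ge1$ on $[3,4]$. For $\sigma\le3$, $A$ does not depend on $t$, and it changes sign from $-$ to $+$ at a point $\sigma_a\in(2,3)$. On $(4,5)$, $\pa_\sigma A<0$. When $\fa=-1$, $A$ vanishes at a point $\sigma_w\in(4,5)$.
\item A trajectory of level at most $22$, with $\min s\ge\sigma_a$ at $t_1$, has $|s_1|\le\frac14$ at $t_0$.
\item A trajectory with $s_2\le26$ at $t_0$ has $s_2\le60$ afterwards. If its level is at least $52$, then $s_2\le1$ for $t\ge t_1$. Moreover $\int_{t_0}^{t_1}\|A\|_{L^\infty}\le B/2$.
\item $\int_{-\infty}^{t_0}\|A-a\|_{L^\infty}\le\frac14$. For $t\le t_0$, we have $|A-a|\le\frac1{2R}$, and $|s_1-\int_t^{t_0}a|\le\frac12$ on the support.
\end{enumerate}
\end{proposition}

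\begin{proof}
Let $\rho_0\le1$ be a bump which is positive on $(0,\eps)$ and has mass $\mu$. Let $\rho_1$, $\beta_1$, $\beta_2$, $\beta_3$ be bumps which are positive on $(\frac12,1)$, $(2,3)$, $(3,4)$, $(4,5)$, with masses $10$, $1+\mu$, $2$, $2$. Put $t_1=t_0+\mu^{-1}+9$. Let $\chi_0(t)$ be a cutoff supported in $[t_1-9,t_1]$ and equal to one on $[t_1-8,t_1-1]$. We prescribe the diagonal values
$$F(t,\sigma,\sigma)=\begin{cases}-\rho_0-\chi_0(t)\rho_1,&\sigma\le1,\ t\ge t_0,\\ \beta_1+\frac12(1+\fa(t))\beta_2-\beta_3,&\sigma\ge1,\ t\ge t_1.\end{cases}$$
They determine $A$ in these ranges, and (2) holds.

On the levels where these values depend on time, $A$ has a strict sign. Each trajectory then crosses the diagonal at most once, and we define $F$ by its value at the crossing. We extend $\fa$ as a constant before $t_1$, and we use the final value of $\fa$ for trajectories which never reach the diagonal. On the other levels, $F$ is a function of the level.

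We cut off the term $\rho_0$ in the region $-\eps\le\min s\le0$, where $A=0$. At time $t_1$, we multiply the terms $\beta_i$ by a cutoff which equals one on $\{s_1\ge0,\,s_2\ge2\}$ and is supported in $\{s_1\ge-\eps,\,s_2\ge1\}$. Only trajectories in the first of these sets meet the diagonal later at those levels. We finally solve \eqref{reduced} backward from $t_1$.

While $\chi_0=1$, we have $A\le-7$ for $\sigma\ge1$. Backward in time, the terms $\beta_i$, the term $\rho_1$ and the trajectories in (3) are therefore in $\{s_1\le1\}$ at time $t_1-9$. Before that time, $A=-\mu$ for $\sigma\ge\eps$. So they reach $|s_1|\le\eps$ at $t_0$. The same bounds, used forward in time, give (4).

The whole support lies in $|s_1|\le3\eps$ at $t_0$. If it lies in $|s_1-\int_t^{t_0}a|\le\delta(t)$, then $|A-a|\le C\delta$. Hence $\delta\le3\eps e^{C(t_0-t)}$ as long as the support meets the diagonal, which lasts for a time $CR$. Afterwards $A=a$. This gives (5) if $\eps$ is small in terms of $R$.
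\end{proof}

Our programs have two times $t_*$ at which $\fa$ passes from $-1$ to $1$. To each of them we attach {\it correctors} $\phi_i$, $0\le i\le m'$, where $m'$ is fixed below. Let $t_e<t_0$ be defined by $\int_{t_e}^{t_0}a=d$, for a large constant $d$. At time $t_e$, $\phi_i$ is a nonnegative bump in the first quadrant, of unit size in the variables $\log x_j$. It is placed on the trajectory of \eqref{reduced} which is at
$$s=(10+i\delta_0,\,11),\qquad\delta_0=(10m')^{-3},$$
at time $t_*$. We subtract from it a bump located at $s_1=d-1$, so that its integral on each horizontal line vanishes. This second bump stays in $s_1<0$ after $t_0$. By (3) and (5), $\Omega(t_e)$ and the correctors lie in
\be\label{box}
|s_1-d|\le2,\qquad-1\le s_2+d\le24.
\ee

\begin{proposition}[Perturbed crosses]\label{perturbed}
Let $\Pi\ge CB$, $h=\e{2\Pi}$ and $|\lambda_i|\le\e\Pi$. In the setting of Lemma \ref{stab}, assume that $|\mathsf r|+\cW[\mathsf r]\le h$ in the region swept by $\omega^e$, by $\Omega$ and by the particles which meet them. Assume that at time $t_e$ the function $\omega^e-\Omega-\sum\lambda_i\phi_i$ is at most $h\e{-B}$, in $L^1$ and in the norm $J^{1/2}$. Then for $t\ge t_0$,
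\be\label{decomp}
\omega^e=\Omega+\sum\lambda_i\widetilde\phi_i+\delta_1+\delta_2.
\ee
Here $\widetilde\phi_i$ carries all but a fraction $o(1)$ of $\phi_i$, and it follows the trajectories of \eqref{reduced} up to $o(1)$. The term $\delta_1$ lies at levels at most $11$, and
$$\|\delta_1\|_{L^1}\les|\lambda|\e{21}+\e{3\Pi/2},\qquad\|\delta_2\|_{L^1}\le\e{5\Pi/4}.$$
Moreover $|K*(\omega^e-\Omega)|\les\e{\Pi/2}$.
\end{proposition}

\begin{proof}
Lemma \ref{stab} gives $J^{1/2}\les|\lambda|\e{21}+h\e{-B}$, and the last bound follows from \eqref{area}. By Duhamel's formula, $\delta$ is the sum of its transported initial value and of the integral of the source. This integral is $\les J^{1/2}+h$ in $L^1$, and at most $\e{\Pi-B}$ in $L^2$.

A particle of level between $-4$ and $25$ keeps its level up to $o(1)$, unless $\int|x||w+\mathsf r|dt\ge\e B$. By Chebyshev's inequality, the exceptional particles have measure at most $\e{\Pi-2B}$. We put what they carry into $\delta_2$, together with the initial error. The heights of all the particles concerned are followed by means of the uniform bound on $w+\mathsf r$.
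\end{proof}

By Proposition \ref{program} (4), neither the cross nor any error created at the heights \eqref{box} ever enters the strip $x_2\le\e{B/2}$.

\section{Turning a layer}\label{scycle}

\subsection{Constants, seeds and layers}

The $n$-th generation has its own unit of length, its own origin moving along the wall, and the parameter $R^nN$ in place of $N$. In these units, all generations use the same constants. We fix an even integer $m=Ck$, and then
$$m'=12m,\qquad\varrho=Cm,\qquad R=\varrho^2,\qquad\Pi=CBm',\qquad\Pi_*=100R\Pi,$$
$$Q_1=100\Pi_*,\qquad E_1=10^4Q_1,\qquad Q_2=2E_1,$$
with large absolute constants $C$. We then choose
$$d,\quad D_1,\quad E_2,\quad D_2,\quad S_1,$$
each large in terms of all the previous constants and of $K_0(R)$. We put $S_2=\varrho S_1$. None of these numbers depends on $T$.

Each generation has two cycles, with constants $(Q,E,D,S)=(Q_i,E_i,D_i,S_i)$, and we put $P=12mS$. In absolute units, $S$ is multiplied by $\varrho$ from each cycle to the next. So the whole stretching before a cycle is at most $\e{-S}$.

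\medskip\noindent{\it Layers}. A {\it layer} of type $(Q,E,D)$ is centered at a particle $\alpha$ and has a finest scale $\tau$. The height of $\alpha$ is $\approx\tau\e{-D}$. In the disk of radius $L=\tau\e{-100E}$ about $\alpha$, the vorticity lies within a distance $\les\tau\e{-E}$ of a curve of slope $o(1)$. In each subdisk of radius $\ell_0=\tau\e{-20E}$, it lies on parallel strips of width at least $\tau$ and of total width $\les\tau\e{-Q}$, and
$$|\pa_{\parallel}^i\nabla^j\omega|\lesssim\ell_0^{-i}\tau^{-j}.$$
We call {\it debris} the other vorticity of the generation in the strip $x_2\le\e B$, not counting the seeds which are yet to act. The layer is {\it isolated} if the debris lies in a narrow horizontal cone about $\alpha$, and if its area within any distance $r$ of $\alpha$ is at most $\e Er^2$.

\medskip\noindent{\it The times of a cycle}. We take $\fa=1$ until the time $t_D$ at which the height of the layer is $\approx\e P$. We take $\fa=-1$ until the time $t_*$ at which this height is $\approx\e S$, and then $\fa=1$ again. The transitions take one unit of time. Let $t_f<t_D$ be the time at which $\ell_0$ times the height is $\approx\e{P-10}$, and let $t_v=t_*-S/4$. These times are fixed in advance. The {\it filament} $f$ is the vorticity within distance $\ell_0$ of $\alpha$ at time $t_f$. Its area is at most
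$$\cA=\e{P+D-Q-11}.$$
The {\it label} $y$ of a particle is its height at time $t_*$. We put
$$y_0=\e{10S},\qquad w_\sharp(y)=\e{-1}\cA/y.$$

\medskip\noindent{\it Seeds}. Each cycle has a wavelength $\lambda\in[y_0\e{S/200},y_0]$, which is chosen in Section \ref{sproof}. Let $r_1=\e1\lambda$ and $r_2=y_0\e{-S/100}$. Let $\chi$ be an even cutoff, supported in $r_1\le|x_1|\le2r_2$ and equal to one on $2r_1\le|x_1|\le r_2$. The {\it seed} is the part of the vorticity which, at time $t_*$, equals
\be\label{seed}
-\theta\,g'(x_2)\chi(x_1-z).
\ee
The center $z$ is a parameter. So is the function $g$, which is supported between $y_0\e{S/150}$ and $y_0\e{-S/150}$ and satisfies $|g^{(j)}|\le C_j\e{P-11S}\lambda^{-j}$.

The number $\theta$ is a product of continuous cutoffs with values in $[0,1]$. The first cutoff enforces
\be\label{clamp}
\sup_{t\le t_*}\|\text{seed}(t)\|_{C^{k+1}}\le\e{P/2}
\ee
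in the original units. Our first use of Lemma \ref{select} is to select the initial values of all the seeds as the pull-backs of \eqref{seed}. We work in the balls \eqref{clamp}, with the $C^{k,1/2}$ topology. The flow has one more derivative than the datum. By induction, the datum is smooth, with norms $e^{O(N)}$.

The other cutoffs are parameters which {\it protect} certain regions. When we protect a moving region, we select these factors so that a seed which has not yet reached its time $t_v$ is switched off if it comes within $|x|/N$ of the region. Here $x$ is measured from the point of the wall below $\alpha$. The factor equals one if the distance is at least twice as large. Lemma \ref{admissible} will show that in the end $\theta=1$.

In a protected region, the later seeds create a tiny harmonic field, and Lemma \ref{thin} applies with $\epsilon=0$. Elsewhere we treat their field as an error $\epsilon\le\e{\varrho P/2}$. A cycle lasts for a time $CP$. The resulting error in the positions is thus below $\e{100P}$, and it will not matter.

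\subsection{The cycle}

Let $V_0$ be the velocity created by everything except $f$, the current seed and the later seeds. Let $x_1=\Gamma^-(t,x_2)$ be the curve transported by $V_0$ which is a short vertical segment at the origin at time $t_D$. Let $\Gamma^+$ be the one which is such a segment at the end of the next stretching phase. The {\it offset} of a particle is its horizontal distance to $\Gamma^+$, referred to time $t_*$ by the flow of $V_0$.

\begin{proposition}[Cycle]\label{cycle}
Assume that Proposition \ref{perturbed} applies. Assume that there is an isolated layer at time $t_f$, whose center $\alpha$ has $x_1=0$ at time $t_D$. Fix a closed range of labels within a factor $\e{\pm S/400}$ of $y_0$ to be protected. The correctors and the seed can be selected so that the following holds.
\begin{enumerate}
\item At time $t_v$, and for labels between $\e{0.9P}$ and $\e{2S}$, the filament consists of two branches. Referred to time $t_*$, they are at distances $\pm b(y)(1+o(1))$ from $\Gamma^-$, where
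$$\e{P+B}\le yb\le\e{P-11},\qquad-3\le yb'/b\le-1+o(1).$$
Each strip of the layer has kept its cross-section, up to an affine map and a displacement of $O(\kappa^{1/4})$ times the finest scale.
\item At time $t_*$, $\Gamma^+-\Gamma^-=b(y_0)(y/y_0)^m(1+O(\e2))$ for $y\le\e{S-CB}$.
\item Let $g_*$ be supported within a factor $\e{\pm S/400}$ of $y_0$, with $|g_*^{(j)}|\lesssim\e{-S/200}b(y_0)\lambda^{-j}$. After $t_v$, the seed adds $g_*(y)+O(\e{S/10}b(y_0))$ to the offsets, for $y$ within a factor $\e{\pm S/200}$ of $y_0$. For the other labels it adds $\les\e1\sup|g_*|$.
\item For $t\ge t_*$, at points with labels $y\le\e{3S}$ and with $|x_1-\Gamma^+|\lesssim x_2$,
\be\label{confine}
\int\frac{|f(x')|}{|x-x'|}dx'\les\min(\sqrt\cA,\cA/x_2).
\ee
The filament changes the offsets of these points by less than $w_\sharp(y)$. A particle with an offset larger than $2w_\sharp(y)$ in absolute value leaves along the wall, on the side of its offset. The part of $f$ with labels above $\e{3S}$ leaves on the left.
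\item For the protected labels, Lemma \ref{thin} applies after $t_v$ with $\epsilon=0$, in charts of height at most $r_1$ and of width $\kappa^{-11}w_\sharp$ at time $t_*$. It applies as long as their width and the horizontal extent of their leaves are at most comparable with their height.
\end{enumerate}
Here we assume that $\lambda\le\kappa^2y$ on the protected labels.
\end{proposition}

\begin{proof}
\step1{The flow of $V_0$} By \eqref{area} and isolation, the debris moves along the wall as in \eqref{reduced}. By the choice of $t_f$, it has reached $s_1<4$ at time $t_D$, and it stays there because $A\ge1$ on $[3,4]$. Near the inner half of the filament it creates a harmonic field. This field is $O(\e{E/2})$ in the frame which follows the linear strain.

After $t_D$, the field $V_0$ is harmonic in the disk of radius $\e{B/2}$. It differs from the field of Lemma \ref{odd} by $O(\e{\Pi/3})$. The graph transform, used forward for $\Gamma^-$ and backward for $\Gamma^+$, shows that these curves are even and analytic for $|x_2|\le\e B$, and are $O(\e{\Pi/3})$.

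Let $\xi=x_1-\Gamma^-(t,x_2)$. Before $t_D$, we measure $\xi$ from the $V_0$-trajectory of $\alpha$. Both $\xi=0$ and $x_2=0$ are invariant. In the coordinates $(\log|\xi|,\log x_2)$, and in the part of the strip where $s_1\ge4$, the field $V_0$ therefore has bounded first derivatives. Its derivatives of order $j$ are $O(\e{-2Bj})$. It preserves $|\xi|x_2$ up to a bounded factor.

Let $\log\xi=\mathcal L(\log\xi_0)$ be the flow on the wall. By incompressibility, the layer is mapped to the curve
$$\log x_2={\rm const}+\log\xi_0-\mathcal L-\log\mathcal L',$$
up to a negligible change of its slope. By Lemma \ref{odd}, $\mathcal L''=o(1)$ and $\mathcal L'=\exp(-\int\pa_\sigma A\,dt+o(1))$. The points which return to the center during the compression have stayed in $s_1>4$, where $\pa_\sigma A\le0$. Those with labels below $\e{2S}$ have spent a time at least $S-CB$ near $\sigma_w$, so that $\mathcal L'\ge2$. This part of the curve is therefore transversal to both coordinate directions, and it satisfies the bounds in (1).

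\step2{The correctors} Let $\gamma_j$ and $v_j$ be the coefficients of $x_2^{2j}$ in $\Gamma^\pm$ and in $V_{0,1}(t,0,x_2)$. Let $a_0=\pa_1V_{0,1}(t,0)$ and $\Lambda(t)=\exp\int_t^{t_*}a_0$. The equation $\pa_t\Gamma=V_{0,1}-V_{0,2}\pa_2\Gamma$ gives $\gamma_j'=(2j+1)a_0\gamma_j+v_j$, up to two errors. One is quadratic in the part of $V_0$ which breaks the symmetry. The other is $\les\sum_{i<j}\e{-12(j-i)}|\gamma_i|$. The main term of $\gamma_j^+-\gamma_j^-$ at time $t_*$ is thus $-\int\Lambda^{2j+1}v_j\,dt$.

Only times $t_*+o(1)$ matter in this integral. The corrector $\widetilde\phi_i$ is then in the horizontal region. Its contribution to $v_j$ has the sign $(-1)^j$ and the size
$$x_2^2x_1^{-2j-1}\approx\e{22-(2j+1)(10+i\delta_0)}.$$
Divide row $j$ by $\e{22-10(2j+1)}$. The resulting matrix, for $0\le i,j\le m'$, has entries of modulus $\approx\e{-(2j+1)i\delta_0}$. The diagonal term dominates its determinant, and so its inverse is at most $\e{-1}$.

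With this normalization, the term $\delta_1$ in \eqref{decomp}, the other bumps and the linear error contribute $\les\e3|\lambda|$. Everything else contributes at most $\e{1.1\Pi}$, since $\Pi\ge CBm'$. The coefficient $b(y_0)y_0^{-m}$ required in (2), where $b(y_0)$ is computed from Step 1, is at most $\e S$. Solving the linear system for the $\lambda_i$ therefore gives values in $[-\e\Pi,\e\Pi]$, and we select them. The Taylor remainder is at most $(y/\e B)^{2m'}$, and (2) follows.

We select the center of the seed at the foot of $\Gamma^-(t_*)$. The seed has level $20S+O(S/10)$. Before $t_*-CS$ it is thus near $\sigma_w$ on the wall, or, still earlier, on its way there from the vertical axis. On the wall it is exponentially farther from the center than the particles with labels above $\e{0.9P}$. Until $t_v$, its field near these particles is tiny and harmonic at scale $|x|$.

\step3{The filament until $t_v$} At time $t_f$, cover the part of $f$ with labels above $\e{0.9P}$ by overlapping squares of side $\e{5B}\max(|\xi|,\e{2B}\ell_0)$. We use them as charts. Condition (a) follows from Step 1 until a chart enters the vertical region during the compression. It holds afterwards as well if $\mathcal L'\ge2$. Condition (b) is part of the definition of a layer, and (c) follows from the bound on the area of $f$.

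We check (d) by continuity in time, for all the charts together. A chart is close only to its neighbors, to its mirror image, and to the corresponding chart of the other branch. The latter has the same heights up to a relative error $\e{\Pi/4}$. There remain the two ends of the covered part. The particles beyond the outer end keep $|\xi|\ge\e{P/9}$ until $t_*$. By \eqref{area}, their heights stay below $\sqrt\cA\e{-P/8}$, which is much smaller. The inner charts with $\mathcal L'<2$ are discarded when they reach the vertical region. Their heights are then $\gtrsim\e{P/2+CB}$, which exceeds $\kappa^{-3}\sqrt\cA$, and \eqref{area} follows them from then on with the required accuracy.

Lemma \ref{thin} gives (1). We protect the charts whose labels are in the chosen range.

\step4{The displacement} For $|t-t_*|\le S/4$, the seed moves by the linear strain up to a relative error $\e{5S}$. Without the cutoff $\chi$, it would create the horizontal velocity $\Lambda g(x_2/\Lambda)$. Referred to time $t_*$, the displacement near the axis is therefore $\theta\int\Lambda^2\mathcal M_tg\,dt$, where $\mathcal M_t$ is the multiplier
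$$\mathcal M_t=\int_0^\infty\chi(\Lambda^2s)|\pa_2|e^{-s|\pa_2|}ds.$$
Later times contribute $\les\e{S/5}b(y_0)$.

Use $C^j$ norms at scale $\lambda$. The inner cutoff changes $\mathcal M_tg$ by $O(r_1/(\lambda\Lambda^2))\|g\|_{C^{j+2}}$, and the outer one by $O(\|g\|_{L^1}/r_2)$. Since $\int\Lambda^2\approx1$, the normalized operator is the identity plus an error $\les\e1$ which loses two derivatives. We invert it on the range of labels in (3) by a finite Neumann series, with a cutoff at each step. This selects $g$ and proves (3), provided that $\theta=1$. That fact is Lemma \ref{admissible}, whose proof uses only the earlier cycles and the position of the seed.

From $t_v$ on, we parametrize the leaves by their height. We use charts no higher than $r_1$, the scale at which the field of the seed is harmonic. Lemma \ref{thin} applies to all of them until $t_*$, with (c) obtained by continuity from the thickness of the branches. The labels below $\e{20S}$ stay far from the seed and keep their former charts. Hence at time $t_*$, the area of $f$ with heights in $[y,(1+q)y]$ is $\les q\cA$, for $q\ge\e{2P}$ and $\e{P/2}\le y\le\e{2S}$. The same bound holds in the vertical region at the lower heights.

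\step5{Confinement} After $t_*$ the heights decrease, up to a factor $e^{o(N)}$. Assume that the integral in \eqref{confine} is $\les x_2(\cA/x_2^2)^\nu$ for $x_2\ge\sqrt\cA$. This holds with $\nu=\frac12$, by \eqref{area}. Then $f$ has changed the relative heights by $\les q:=(\cA/x_2^2)^\nu$. So the bound on the area in Step 4 persists for relative widths at least $q$. The integral is therefore
$$\les\sqrt{q\cA}+\cA/x_2,$$
and we may replace $\nu$ by $(1+\nu)/2$ on a slightly smaller range of labels. This proves \eqref{confine}.

Referred to time $t_*$, the velocity $\cA/x_2$ becomes $\cA/y$. A particle whose offset exceeds $2w_\sharp$ enters the horizontal region at a distance much larger than $\sqrt\cA$, and it goes on leaving. For labels above $\e{3S}$, (2) gives an offset below $-\e{5P/12}$, which is much larger than $\sqrt\cA$ in absolute value. This proves (4). It also gives conditions (c) and (d) after $t_*$, and hence (5).
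\end{proof}

By (1) and (3), we may prescribe the offset $o(y)$ of a chosen leaf of the right branch. We take $g_*=o-b+\Gamma^+-\Gamma^-$, where $b$ now denotes the exact position of this leaf in the charts $Z$. Without the seed, the right branch crosses $\Gamma^+$ once, at $y_0$ up to a relative error $O(\e2)$. The left branch stays on the left.

\section{Proof of Theorem \ref{main}}\label{sproof}

Fix an odd smooth function $G_0$, supported in $1\le|s|\le3$. We require that it increase on $[1,2]$ to a value above $\frac\pi2\|F\|_{L^\infty}+1$, with $G_0'\gtrsim G_0$ until it reaches that number. A {\it parent} is a part of a layer in which the vorticity is $\pm G_0(\varphi)$, where $\varphi$ is transported and is bi-Lipschitz across the layer, at the scale of the thickness of this part. Lemma \ref{thin} preserves parents.

The first cycle starts from a layer made of two parents of comparable thickness, at a distance $\approx\tau\e{-E_1/2}$ from each other.

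\subsection{The first cycle: writing the table}

Let $f_e$ be at most $\e{-\Pi_*}$ functions of one variable, bounded by $\frac\pi2\|F\|_{L^\infty}+1$. We assume that they are Lipschitz at a scale $\mathsf h$, and supported in intervals of length at most $\mathsf h\e{-\Pi_*}$. They may depend on later parameters. We call them the {\it entries}. The scale $\mathsf h$ shrinks with the layer, and its ratio to the height is fixed by the construction below.

\begin{proposition}[The table]\label{table}
The first cycle can be made to produce an isolated layer of type $(Q_2,E_2,D_2)$ for the second cycle. Its lowest part is a parent. Its other parts are the entries, up to a uniform error $\e{\Pi_*}$, and two more strips. The parent and these two strips are thinner than $\e{\Pi_*}\mathsf h$. The distances between these parts are at least $\tau\e{-E_2/2}$.
\end{proposition}

\begin{proof}
\step1{The offset} Let $w$ be the thickness of the outer parent at the label $y_0$, and let $d_0$ be the distance between the parents. Let $W_0=\e{-1}w_\sharp$, so that $W_0\le\e{-2Q_1}w$. In terms of the labels, we take
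$$\lambda=y_0\e{D_2-E_1/2},\quad h_0=\lambda\e{-6Q_1},\quad\mathsf h=h_0\e{-3\Pi_*},\quad H=y_0\e{D_2-E_2}.$$
We protect the labels near $y_0$. We prescribe the offset $o$ of the center of the outer parent on an interval of length $O(H)$ there. As $y$ increases:
\begin{itemize}
\item $o$ falls linearly from $\frac32d_0$ to $\frac12d_0$ over a length $\lambda$, so that the inner parent crosses the axis;
\item $o$ then falls to about $W_0$;
\item $o$ equals a function $\gamma$ on an interval $I$ of length $3H$, at a distance $H$ from this crossing;
\item $o$ finally falls to $-d_0$.
\end{itemize}
The function $\gamma$ is constant on the outer thirds of $I$, with values within $W_0/2$ of $W_0$ and of $-W_0$. On both sides we join $o$ to the unperturbed offset without any other crossing, within a relative distance $\e1$ of $y_0$.

The function $\gamma$ is a parameter. It is smooth at scale $\lambda$, it is bounded by $2W_0$, and $[\gamma]_{C^{1/2}}\le NW_0h_0^{-1/2}$.

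Let $t_a$ be the time at which the linear part has slope one. Proposition \ref{cycle} (5) applies until $t_a$. From then on we use Lemma \ref{stretch}, with unit of length $w$, in the slab of half-width $d_0/4$. We select $\alpha$ on the central curve of the inner parent so that it has $x_1=0$ at the next time $t_D$. This is possible because the particles with offsets $\pm2w_\sharp$ leave on opposite sides.

Let $t_b$ be the time at which the horizontal stretching since $t_a$ is $\e{-150E_2}$. Consider the vertical line through $\alpha$ at time $t_b$, and follow it backward. It stays almost vertical, and its offset is $O(w_\sharp)$. At time $t_a$ it crosses the inner parent transversally. Since $|\nabla v|\lesssim1$, this crossing is a parent at time $t_b$.

\step2{The values on the stable curve} On $I$, Proposition \ref{cycle} (5) applies until the later time $t'$ at which the width of the charts equals their height. The field $K^\sharp*f$ has moved this part of the filament by a constant, up to $O(\e{21Q_1}w)$. Indeed, its horizontal component is a truncated Hilbert transform of the mass per unit height, and this mass is constant near $I$ up to the error in Lemma \ref{thin}. So at time $t'$ the vorticity on $I$ has the form required in Lemma \ref{stable}, with $G=\pm G_0\circ\varphi$ and $e=\e{20Q_1}$. In the units of that lemma, $\kappa^7\le E_0\le1$ and $\min(W,|I|)\ge\kappa^{-40}$. The lemma therefore applies.

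Let $x_*(y)$ be the stable curve of Step 1, with the above constant subtracted. Let $Y(y)$ be the height of its points at time $t_b$, which is bi-Lipschitz up to the linear compression. The vorticity at the height $Y(y)$ is $G((x_*-\gamma)/w)+O(e)$.

We place the entries along the middle third of $I$, at equal distances, and we choose a function $p$ as follows. It rises from $-W_0$ to the middle of the interval between the two lobes of $G$, it stays there between the entries, and it finally rises to $W_0$. On an entry, $G(p(y)/w)=f_e(Y(y))+O(\e{2\Pi_*})$. By the choice of $G_0$, we can take $|p'|\lesssim W_0/h_0$.

We select $\gamma$ as the mollification at scale $\lambda$ of $x_*-p$, extended by constants. By Lemma \ref{stable}, its H\"older constant is
$$O(W_0h_0^{-1/2})+O(ew\lambda^{-1/2}),$$
and so it is an admissible value of the parameter. The error due to the mollification is $\les\e{Q_1}w$. The entries thus have the required values. The two additional strips come from the two rises of $p$.

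\step3{Persistence of the new layer} At time $t_b$, Lemma \ref{stretch} gives regularity along the curves at a scale much larger than $L^2/\tau$ on the disks of radius $\ell_0$, after an increase of $t_b$ by a fixed multiple of $E_2$. Here $\tau$ is the finest scale at time $t_a$, compressed by the strain. Our choice of $\lambda$, $\mathsf h$ and $H$ gives the bounds required for a layer of type $(Q_2,E_2,D_2)$. We protect the slab near these labels until $t_b$, and the disk of radius $L$ afterwards.

By Proposition \ref{cycle} (4), the rest of the filament keeps offsets of size $\gtrsim d_0$, and it leaves along the wall. It creates a gradient $\les w_\sharp/d_0$ at $\alpha$. The vorticity which comes from the slab has area $\les r\tau\e{-E_2}$ within a horizontal distance $r\ge L$ of $\alpha$. By \eqref{area}, it moves away from $\alpha$ at the rate of the strain, and so this bound persists. Hence nothing enters the disk of radius $L$, and the layer is isolated once the rest of the filament has left the vertical region. The vorticity outside the disk creates inside it a harmonic field, whose gradient is the diagonal strain up to $o(N)$.

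We now apply Lemma \ref{thin} on successive intervals in which the stretching is $\e{-10E_2}$. The charts are squares of side $\ell_0$ which cover the layer. They remain almost affine, because $\e{-40E_2}\ell_0\le\e{40E_2}L$. Conditions (c) and (d) follow by continuity, for all the charts together. At the end of such an interval, a length $\tau$ along the layer has become the new length $\ell_0$. So the definition of a layer holds again. After boundedly many steps we reach the next time $t_f$.
\end{proof}

\subsection{The second cycle: assembling the cross}

In this subsection, $\e\cdot'$ and $s$ refer to the next generation, and $h=\e{2\Pi}'$.

\begin{proposition}[The next generation]\label{next}
The entries and the second seed can be chosen so that the next cross satisfies the assumptions of Proposition \ref{perturbed}. The cycle also produces an isolated layer with two parents for the first cycle of the next generation.
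\end{proposition}

\begin{proof}
\step1{The offset} Let $\mathsf h/y$ be the ratio of the scale of the entries to the height of their layer. The new unit of length is defined by
$$r^2=\e{P-\Pi_*/2}\,\mathsf h/y.$$
Let $t_e$ be the time at which the label $y_0$ is at $s_2=-d-2$. We keep $\fa=1$ until the new time $t_0-1$, and we take $\fa=0$ from $t_0$ on. In the new units, this is the outer strain of Proposition \ref{program}.

Divide the labels which correspond to \eqref{box} into {\it lines} of logarithmic height $h$. The entry $f_e$ is the section of $\Omega+\sum\lambda_i\phi_i$ at time $t_e$ through the middle of the line $e$, dilated by a factor $c_e$. It has integral zero. The numbers $c_e$ and the vertical compression between $t_*$ and $t_e$ are parameters. We select them equal to the values produced by the flow. By Proposition \ref{cycle} (1) and the choice of $r$, they lie in the range allowed in Proposition \ref{table}.

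On the line $e$, we prescribe the offset zero for the center of the entry $e$. The transitions from one entry to the next take place in {\it margins}, which occupy a fraction $h^{100}$ of the lines.

Let $y_1$ be the label with $s_2+d=20B$, and let $\tau$ be the finest scale of the filament there. For $|y-y_1|\le\lambda$, we give the parent the offset
$$d_1\Big(\frac{(y-y_1)^2}{\delta^2}-1\Big),\qquad d_1=\tau\e{-E_1/2}',\qquad\delta=y_1\e{D_1-E_1/2}'.$$
The parent is the innermost part of the branch, and $d_1$ is much smaller than its distance to the entries. So only the parent crosses the axis, and it does so twice.

Between $y_1$ and the lines, we take $o=b(y)/2$. Below $y_1$ we take $o=b(y)-b(y_1)/2$, over a range of labels of ratio $\e1$. We then return to the unperturbed offset, and we do the same above the lines. All this can be done with a wavelength $\lambda\ge\e{CQ_2}y_0$. We protect the lines and the labels near $y_1$.

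\step2{The lines at time $t_e$} Since $d\gg Q_2$, Proposition \ref{cycle} (5) applies on the lines, away from the margins, until $t_e$. It remains to bound the displacement caused by $K^\sharp*f$. In the new units, $\cA\le h^{-2}$. We measure the displacement by the change of $x_2(x_1-\Gamma^+)$.

The labels which exceed ours by a factor $h^{-10}$ contribute $\les\cA h^{10}$. So do those which are smaller by this factor, because of their mirror images. For the remaining labels, we cut each entry into horizontal slices at time $t_v$. A slice has mass zero, up to $\e{\Pi_*/2}$ times its width. The parent and the two additional strips are as small as these errors. By \eqref{confine}, a slice keeps a diameter $\les\sqrt\cA$, and this is at most $\e{d/2}'$ times the cutoff length of $K^\sharp$. These labels therefore contribute $\les\cA(\e{\Pi_*/2}+\e{d/4}')$.

The total is at most $h^7$. Let $\omega^e$ be the union of the selected entries, without the margins. Each entry is at its place, and $\Omega$ varies by $O(h)$ across a line. So $\omega^e(t_e)$ satisfies the assumption of Proposition \ref{perturbed}.

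\step3{The remaining velocity} We call {\it exterior} all the older vorticity, together with the part of $f$ which has $|x_1|\ge\e{-3d}'$ at time $t_e$. Since $E_2\gg Rd$, this includes the other entries on each line. The exterior moves away until $t_0$. Afterwards the old strain is $o(N)$, and by \eqref{area} the exterior stays far until time $T$.

We let the new origin move along the wall with the exterior velocity. By oddness, the linear part of this velocity is $b(t)(x_1,-x_2)$, and $b(t)$ is the old strain up to $o(N)$. Its nonlinear part satisfies the bounds on $\mathsf r$ with room to spare.

The crossings at $y_0$ and $y_1$, and so all the later generations, have area at most $\e{D_1/2}'$ in this zone. Their contribution is bounded by \eqref{area}, and that of the seeds by their amplitude.

The margins have area $\les h^{98}$, and so their velocity is $\les h^{49}$. This is enough once the lines are below the height $h^{-12}$. Before that, the margins stay within a relative distance $h^{10}$ of their nominal heights. These neighborhoods have logarithmic measure $\les h^9$, and on them $|x||\mathsf r|\les\cA$ by \eqref{confine}. Elsewhere $|x||\mathsf r|\les h^{80}$. Hence $\cW[\mathsf r]\les h^{5/2}$, and Proposition \ref{perturbed} applies.

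\step4{The parents} Near $y_1$, Proposition \ref{cycle} (5) applies in charts of height $\sim\delta$, until $d_1$ and $\delta$ have become equal. We then use Lemma \ref{stretch} in a slab of half-width $10d_1$, and we select $\alpha$ as before. The two crossings are transversal. They give two parents, at a distance $\approx\tau\e{-E_1/2}'$ from each other. Since $Q_2\le RQ_1$, they form a layer of type $(Q_1,E_1,D_1)$ in the new units.

Step 3 of the proof of Proposition \ref{table} applies to this layer, with one addition. Between $t_0-1$ and $t_1$ the strain is not positive. The layer is then at a height at most $\e{19B}'$, and the rest of the filament has left. So the off-diagonal part of the gradient is at most $\e{10B}'$, while the total compression is at most $\e{-B}'$. Since $E_1\gg B$, we can include this whole period in one application of Lemma \ref{thin}.
\end{proof}

\subsection{The past of the seeds}

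\begin{lemma}[The cutoffs are inactive]\label{admissible}
Assume that all the earlier cycles have been constructed, and that the center of the current seed has been selected. Then $\theta=1$.
\end{lemma}

\begin{proof}
We follow backward in time a particle in the support of \eqref{seed}. We show that it stays away from the other vorticity and from the protected regions.

\step1{The current generation} Backward from $t_*$, the particle moves along the wall to $\sigma_w$. Before $t_D$ it comes back, crosses the diagonal, and rises along the vertical axis to $\sigma_a$, where it stays until $t_1$. Its level is $O(S)$, so that the filament and the debris near it are far too small to affect this motion.

By Proposition \ref{program} (4), at time $t_0$ it has $26\le s_2\le B$, and it has stayed at a distance $\e{2B}$ from the cross and from its errors. By Lemma \ref{odd}, $\int|\nabla u|$ along this path is at most the variation of $\log x_2$, plus $o(N)$. This is at most $CSN$.

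\step2{The earlier cycles} In the preceding cycle, the particle has a label strictly between $y_1$ and the lines. Its offset is $O(w_\sharp)$, by Proposition \ref{cycle} (4). Since $o=b/2$ there, it was halfway between $\Gamma^-$ and the right branch before the displacement. The flow of $V_0$ is bi-Lipschitz in logarithmic coordinates. So at the time $t_f$ of that cycle the particle is below the layer, at a fixed fraction of its height.

This property passes from each cycle to the previous one. Indeed, the fraction of the height is kept while the layer is stretched. In the cycle which produced the layer, the particle thus has the label $\nu y_0$ or $\nu y_1$, with $\nu$ in a compact subset of $(0,1)$, and its offset is $O(w_\sharp)$. Before the displacement, its distance to $\Gamma^-$ was $\nu^mb(y_0)$ or $b(y_1)/2$, up to a factor $1+o(1)$. This is again a fixed fraction of $b$ at its own label.

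In all these cases, both the height and the distance to $\Gamma^-$ differ by a fixed factor from those of the protected particles. The distance to the protected regions is therefore $\gtrsim|x|$ at all times. So the protecting factors equal one.

\step3{The derivatives} The distance of the particle to an earlier filament is always much larger than the thickness of that filament, and the particle passes through the holes of the earlier seeds. Hence $|\nabla u|\le CR^jN$ along its path during the generation $j$, where $N$ is the original parameter. Its distance to all the vorticity, except the seeds controlled by \eqref{clamp}, is at least $\e{CS}$.

In the units of the current cycle, we thus have $\int_0^{t_*}|\nabla u|\le CSN$, and $|\nabla^ju|\le\e{-CjS}$ for $j\le k+1$. The pull-back of \eqref{seed} has $C^{k+1}$ norm at most $\e{P-C(k+1)S}$. Since $P=12mS$ and $m=Ck$, this is much smaller than $\e{P/2}$.
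\end{proof}

\subsection{End of the proof}

The generation $n=0$ is placed directly in the datum, with $t_0=0$ and with the unit of length $\e{10\Pi}$. It consists of $\Omega(t_0)$, of the correctors, and of two horizontal parents at the height $\e{20B}$, cut off horizontally at that same scale. We select $\alpha$ as before, and Step 3 of the proof of Proposition \ref{table} brings this layer to the first time $t_f$. On $\T^2$, the difference between the periodic kernel and $K$ creates a harmonic field, which we count in $\mathsf r$.

We apply Propositions \ref{table} and \ref{next} in turn. Each generation takes the same time $K_*$, which depends only on $k$. We stop after $\lfloor T/K_*\rfloor+1$ generations. All the parameters have been selected in a definite order, and Lemma \ref{select} gives a datum for which all the selections hold.

By \eqref{clamp}, the seeds are small in $C^k$. The datum is therefore smooth, supported in a small disk and bounded by an absolute constant, and
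$$\|\omega_0\|_{C^k}\le e^{C_*N},$$
where $C_*$ depends only on $k$.

Let $t\le T$ and $n=\lfloor t/K_*\rfloor$. The unit of length of the generation $n$ is at most $\exp(-2R^nN)$. By Proposition \ref{program} (1) and \eqref{decomp}, there is a point where $|\omega(t)|\ge1$ at a height at most $\exp(-R^nN)$. The vorticity vanishes on the wall. Hence
$$\|\omega(t)\|_{C^{0,\beta}}\ge\exp\big(\beta R^{t/K_*-1}N\big),\qquad0<\beta\le1.$$
We take $N=C_*^{-1}\log M$. We finally replace $\omega(t)$ by $C^{-1}\omega(t/C)$, in order to normalize the amplitude. This proves Theorem \ref{main}. \hfill$\Box$

\end{document}
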